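\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[in]{fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{problem}[lemma]{Problem}
\newtheorem{fact}[lemma]{Fact}
\newcommand{\eps}{\epsilon}
\newcommand{\nr}[1]{\|#1\|_{(r)}}

\begin{document}
\title{Approximating Large Frequency Moments\\ with an Optimal Number of Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to a constant factor, the space needed for a one-pass $(1\pm\eps)$-approximation of the frequency moment $F_k$ of an insertion-only stream, for every real constant $k>2$. For streams over $\{1,\dots,n\}$ of length at most $m$, where $m\ge n$, and for every $0<\eps\le 1/2$, the answer is
\[
\Theta\Big(n\log\big(1+\min\{\eps^{-2}n^{-2/k},\,m/n\}\big)+\log\log m\Big)\quad\text{bits}.
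\]
In particular, $O(n^{1-2/k}/\eps^2)$ bits suffice for streams of polynomial length. Earlier algorithms either lose a logarithmic factor, or require $k>3$ and lose a power of $1/\eps$.
\end{abstract}

\section{Introduction}

A streaming algorithm reads a long sequence once and must summarize it in a small memory. The frequency moments are among the basic statistics that such a summary should provide. We work in the following model.

\begin{definition}
A \textbf{stream} is a sequence of at most $m$ elements of $[n]=\{1,\dots,n\}$. The \textbf{frequency} $f_x$ is the number of occurrences of $x$. For $k>0$ the $k$-th \textbf{frequency moment} is $F_k=\sum_x f_x^k=\|f\|_k^k$, and $F_0$ is the number of distinct elements that occur.
\end{definition}

The question below goes back to Alon, Matias and Szegedy \cite{ams}.

\begin{problem}
How many bits of memory are needed to output, after one pass and with probability at least $2/3$, a number in $[(1-\eps)F_k,(1+\eps)F_k]$?
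\end{problem}

Let $k>2$. Following \cite{ams,bjks}, Chakrabarti, Khot and Sun \cite{cks} proved that $\Omega(n^{1-2/k})$ bits are necessary. Ganguly \cite{gan12} proved the bound $\Omega(\eps^{-2}n^{1-2/k}/\log n)$, and Woodruff and Zhou \cite{wz} raised it to $\Omega(\eps^{-2}n^{1-2/k})$, for $\eps=\Omega(n^{-1/k})$.

On the algorithmic side, Indyk and Woodruff \cite{iw} attained the exponent $1-2/k$. A series of improvements, including \cite{ako,gan15,gw}, led to linear sketches with $O(\eps^{-2}n^{1-2/k}+\eps^{-4/k}n^{1-2/k}\log n)$ counters of $O(\log n)$ bits each. Braverman, Katzman, Seidell and Vorsanger \cite{bksv} removed all logarithmic factors. They obtained $O(n^{1-2/k})$ bits for $k>3$, constant $\eps$ and $m=n^{O(1)}$; for variable $\eps$ their bound carries a factor $\eps^{-20}$. To our knowledge, the order of the space complexity has remained open for $2<k\le3$, even with constant $\eps$, and for every $k>2$ when $n^{-1/k}\ll\eps\ll1$.

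\subsection{Main Result}

We close these gaps. Our algorithms are charged for every bit they store, including the seeds of hash functions. Logarithms are binary.

\begin{theorem}\label{thm:main}
Fix a real $k>2$. For all $m\ge n\ge2$ and $0<\eps\le1/2$, the one-pass space complexity of $(1\pm\eps)$-approximating $F_k$ with probability $2/3$ is
\[
\Theta\Big(n\log\big(1+\min\{\eps^{-2}n^{-2/k},\,m/n\}\big)+\log\log m\Big)
\]
bits, where the constants depend only on $k$. For $\eps\ge n^{-1/k}$ this is $\Theta(\eps^{-2}n^{1-2/k}+\log\log m)$.
\end{theorem}

The contribution is the upper bound. The lower bound is that of \cite{wz}, completed for very small $\eps$ by a short indexing argument. The main tool is a structure that estimates individual frequencies with a constant number of bits per counter, on average. For a random variable $X$ write $\nr{X}=(E|X|^r)^{1/r}$ and $X_+=\max\{X,0\}$.

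\begin{theorem}\label{thm:pq}
Fix $q\in(2,3]$, an integer $r\ge2$ and $c\ge1$. For $t\ge1$ and $1\le N\le n^c$ there is a one-pass algorithm that uses $O(N/t^2)+n^{1-2/q}\log^{O(1)}n$ bits and has the following property. From its final state one can compute an estimate $g_x\ge0$ for any $x\in[n]$. If $F_1\le n^c$ and $F_0\le N$, then for every $x$,
\[
\nr{g_x-f_x}=O(t\bar u),\qquad \nr{(g_x-f_x)_+}=O(\bar u),\qquad\text{where } \bar u=\|f\|_q/N^{1/q}.
\]
\end{theorem}

\subsubsection*{Additional results}

Take $N=n$, $t=\eps n^{1/k}\ge1$ and $q<k$. Then Theorem \ref{thm:pq} answers frequency queries with error $O(\eps\|f\|_k)$ in $O(\eps^{-2}n^{1-2/k})$ bits. We also show that in the upper bound for $F_k$, a bound on the number of distinct elements can replace $n$. A result of this kind, with three passes and $k\ge7$, appears in \cite{bksv}.

\begin{theorem}\label{thm:sparse}
Fix $k>2$. Given a bound $d\ge F_0$ and $d^{-1/k}\le\eps\le1/2$, one can $(1\pm\eps)$-approximate $F_k$ in one pass, with probability $2/3$, using $O(\eps^{-2}d^{1-2/k}+\log\log n+\log\log m)$ bits.
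\end{theorem}

We treat only constant failure probability, and we make no attempt to optimize the running time.

\subsection{Roadmap}
Section \ref{sec:pq} proves Theorem \ref{thm:pq}. Section \ref{sec:mart} turns frequency estimates into an estimate of $F_k$. Section \ref{sec:sparse} handles long streams and large universes and proves Theorem \ref{thm:sparse}. Section \ref{sec:main} proves Theorem \ref{thm:main}. The rest of this section discusses related work and explains the ideas informally.

\subsection{Related work}

The closest work is \cite{bksv}, and we take several ideas from it. These are the division of the stream into rows, the selection of samples by a hash function, the short signatures that grow as a sample survives rounds, and the martingale view of the subsampling of \cite{iw}. Sampling an element and then counting it underlies sample-and-hold \cite{ev}, pick-and-drop sampling \cite{bo} and the algorithm of \cite{jwz}. Short signatures also give optimal algorithms for the needle problem \cite{needle} and for $\ell_2$ heavy hitters that are placed at random in the stream \cite{vy}. In our setting the whole order is adversarial. Our counters are variants of those of Morris \cite{morris}. The telescoping in Section \ref{sec:mart} is in the spirit of multilevel Monte Carlo \cite{giles}.

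When deletions are allowed, an additional logarithmic factor is necessary \cite{lw}. For $k=2$ such a factor is necessary even without deletions \cite{bz}. Theorem \ref{thm:main} shows that in insertion-only streams it disappears as soon as $k>2$.

\subsection{An Illustrative Example}

Consider the basic instance of \cite{bksv}. A stream of length $N$ is cut into $t$ rows. One element $x$ occurs once in every row, and every other element occurs at most once. In each row a new hash function selects a $1/t$ fraction of the universe. Then $x$ is selected in some row with constant probability, and a row contains about $N/t^2$ selected updates.

We write each selected update into a hashed cell of a table of size $O(N/t^2)$, and keep only a signature of constant length. A sample that is seen again moves to a second table, which has fewer cells and longer signatures, and so on. A sample of $x$ keeps moving. Any other sample moves only after a collision of signatures. The sizes of the tables decrease geometrically, so $O(N/t^2)$ bits suffice.

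\subsection{Intuition}

\subsubsection*{Overwriting instead of competition}
In a general stream $x$ may be spread unevenly, and many other elements may repeat. In \cite{bksv} the samples compete, and the analysis looks for rows in which $x$ is frequent and its rivals are not. We drop the competition: a new sample overwrites whatever is in its cell.

Suppose that $F_q\le N$ for some $q>2$. Sample each update with probability $1/t$, and let table $\gamma$ hold the samples that have been seen about $2^\gamma$ times. This table receives about $N2^{-\gamma(q-1)}/t$ samples. If it has $2^{-\delta\gamma}N/t^2$ cells, its contents are replaced about $t2^{-\gamma(q-1-\delta)}$ times. One replacement harms only samples of $x$ that were taken within a stretch of about $2^\gamma$ of its occurrences. Hence only $\sum_\gamma t2^{-\gamma(q-2-\delta)}=O(t)$ occurrences of $x$ are bad starting points, whatever the order of the stream. This sum converges for every $q>2$ if $\delta$ is small.

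\subsubsection*{Bursts}
With one hash function per row, many occurrences of $x$ in a single row give it only one chance to be selected. We therefore run several lanes. In lane $\beta$ each update picks one of $2^\beta$ hash functions of its row at random. This costs $O(\beta)$ more bits per sample. But $x$ needs lane $\beta$ in only $O(t2^{-\beta})$ rows, and this lets us shrink the tables of that lane geometrically.

\subsubsection*{From frequencies to moments}
Our frequency estimates are biased, so their $k$-th powers cannot simply be added. We estimate the bias on a random half of the universe, where more accuracy is affordable, and then recurse. An element leaves the recursion once its estimate has relative error about $\eps$. Both the space and the variance then form geometric series.

\section{Estimating Frequencies and Proving Theorem \ref{thm:pq}}\label{sec:pq}

In this section $q\in(2,3]$ and $r\ge2$ are fixed, and $C$ denotes constants that may change from line to line. We use two published results.

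\begin{fact}[\cite{iw,ako}]\label{fact:track}
Fix $q>2$. For streams over $[n]$ of length $n^{O(1)}$, there is a one-pass algorithm with $n^{1-2/q}\log^{O(1)}n$ bits that returns $\nu\in[\|f\|_q,2\|f\|_q]$ with probability $2/3$.
\end{fact}

Taking the median of $O(\log n)$ copies makes this estimate correct for all prefixes simultaneously, except with probability $n^{-c'}$, for any desired constant $c'$.

\begin{fact}[{\cite[Theorem 21.1]{burk}}]\label{fact:burk}
Let $M$ be a sum of martingale differences $X_j$, and let $S$ be the sum of their conditional variances. For $r\ge2$ we have $\nr{M}\le C_r\big(\|S\|_{(r/2)}^{1/2}+\nr{\max_j|X_j|}\big)$.
\end{fact}

\subsection{Counters with Increasing Precision}

Let $u\ge1$ and $\kappa\le1$ be powers of two. For $\gamma=0,1,\dots$ put
\[
v_\gamma=(2^\gamma-1)u,\qquad w_\gamma=\max\{1,\kappa u4^{-\gamma}\}.
\]
Each position $i$ of the stream gets an independent uniform \emph{coin} $\xi_i\in\{1/u,2/u,\dots,1\}$, which is discarded after that update. The position is \emph{$\gamma$-visible} if $\xi_i\le1/w_\gamma$. A $\gamma$-visible position is also $(\gamma+1)$-visible.

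A counter is in \emph{round} $\gamma$ when its value lies in $[v_\gamma,v_{\gamma+1})$. Its admissible values in that round have the form $v_\gamma+jw_\gamma$, and there are $2^\gamma u/w_\gamma\le8^\gamma/\kappa$ of them. When a counter in round $\gamma$ is offered a position, it grows by $w_\gamma$ if the position is $\gamma$-visible, and is otherwise unchanged.

Let $T_\gamma$ be the number of offers needed to get from $v_\gamma$ to $v_{\gamma+1}$. It is a sum of $2^\gamma u/w_\gamma$ geometric variables of mean $w_\gamma$. Thus $E\,T_\gamma=2^\gamma u$ and $\nr{T_\gamma}\le C2^\gamma u$.

\begin{lemma}\label{lem:counter}
\begin{enumerate}
\item[(a)] If a counter starts at an admissible value $V_0$ and has value $V$ after $h$ offers, then $\nr{V-V_0-h}\le C_r\sqrt\kappa\,u$ for every $r\ge2$.
\item[(b)] For $\gamma\ge1$ and any integer $h\ge0$ we have $P(T_{\gamma-1}\le h)\le4(1+h/u)^{q-1}2^{-\gamma(q-1)}$.
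\end{enumerate}
\end{lemma}
\begin{proof}
(a) Each increment has conditional mean $1$, so $V-V_0-h$ is a sum of martingale differences. They are bounded by $\kappa u$. In round $\gamma$ their conditional variance is $w_\gamma-1\le\kappa u4^{-\gamma}$. The time spent in round $\gamma$ is stochastically dominated by $T_\gamma$. Hence $\|S\|_{(r/2)}\le\sum_\gamma\kappa u4^{-\gamma}\cdot C2^\gamma u\le C\kappa u^2$, and Fact \ref{fact:burk} applies.

(b) Let $w=w_{\gamma-1}\le u$, and let $B$ be binomial with parameters $h$ and $1/w$. Then
\[
P(T_{\gamma-1}\le h)=P(wB\ge2^{\gamma-1}u)\le\frac{h^2+hw}{4^{\gamma-1}u^2}\le4y^2,\qquad y=(1+h/u)2^{-\gamma}.
\]
Finally, $\min\{1,4y^2\}\le4y^{q-1}$.
\end{proof}

The \emph{ideal counter of $x$ started after position $i$} is a counter that is offered all later occurrences of $x$. It is used only in the analysis.

\subsection{The Game}\label{sec:game}

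\subsubsection{Assumptions and Parameters}

We first assume that we are given powers of two $N,t,u$, of size $n^{O(1)}$, such that
\begin{equation}\label{eq:assume}
u\ge8,\qquad 1\le t\le N^{1/q},\qquad F_1\le Nu,\qquad F_q\le Nu^q.
\end{equation}
In particular $f_x\le uN^{1/q}$ for all $x$. The game uses counters with $\kappa=1$, so a position is $\gamma$-visible with probability at most $4^\gamma/u$. Table \ref{tab} lists the parameters. The constant $A$ is a large power of two that is fixed in Lemma \ref{lem:win}; until then, the constants $C$ do not depend on $A$.

\begin{table}[h]
\centering
\begin{tabular}{|l|l|}
\hline
$\delta=(q-2)/7$ & rate at which the tables shrink\\ \hline
$R=Nu/t$ & length of a row; there are at most $t$ rows\\ \hline
$0\le\beta\le\log t$ & lanes\\ \hline
$0\le\gamma\le K=\lceil\log(AN^{1/q})\rceil$ & rounds\\ \hline
$c_{\beta,\gamma}$ & table size: least power of two $\ge A^2(N/t^2)2^{-\delta(\beta+\gamma)}$\\ \hline
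$b_{\beta,\gamma}=3\beta+(r+12)\gamma+\log A$ & signature length\\ \hline
$\Lambda_\gamma=A4^\gamma$ & lifetime, in rows\\ \hline
\end{tabular}
\caption{Parameters of a game.}\label{tab}
\end{table}

A \emph{ticket} of lane $\beta$ is a triple $\rho=(\beta,a,\omega)$, where $a\in[t]$ is a row and $\omega\in[2^\beta]$ is a \emph{label}. Its \emph{$\gamma$-window} consists of the rows $a,\dots,a+\Lambda_\gamma-1$. A \emph{key} is a pair $(x,\rho)$ with $x\in[n]$.

A $3$-wise independent hash function gives each key a uniform string of $O(\log^2n)$ bits. Disjoint parts of this string determine the following: whether the key is \emph{active}, which has probability $1/t$; and, for each round $\gamma$, a \emph{cell} in $[c_{\beta,\gamma}]$ and a \emph{signature} of $b_{\beta,\gamma}$ bits.

\subsubsection{The Algorithm}

For each pair $(\beta,\gamma)$ we keep a table with $c_{\beta,\gamma}$ cells. A cell is either empty or holds one \emph{player}. A player consists of a ticket of lane $\beta$, a signature, and a counter in round $\gamma$. An element $x$ \emph{matches} a player with ticket $\rho$ in table $(\beta,\gamma)$ if $(x,\rho)$ is active and its cell and signature for round $\gamma$ are those of the player.

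The operation $\textsc{Write}(x,\rho,\gamma)$ goes to the cell of $(x,\rho)$ in table $(\beta,\gamma)$. If that cell holds a player with ticket $\rho$ that $x$ matches, it does nothing. Otherwise it overwrites the cell with a new player, who has ticket $\rho$, the round-$\gamma$ signature of $(x,\rho)$, and counter $v_\gamma$.

When $x$ arrives at position $i$, in row $a$, we do the following in each lane $\beta$.
\begin{enumerate}
\item For each $\gamma$, delete from table $(\beta,\gamma)$ the players whose $\gamma$-window does not contain $i$.
\item For $\gamma=K,K-1,\dots,0$, offer $i$ to each player of table $(\beta,\gamma)$ that $x$ matches. If the counter of a player with ticket $\rho$ reaches $v_{\gamma+1}$, delete that player and, if $\gamma<K$, call $\textsc{Write}(x,\rho,\gamma+1)$.
\item Draw a uniform label $\omega\in[2^\beta]$ and put $\rho=(\beta,a,\omega)$. If $i$ is $0$-visible and $(x,\rho)$ is active, call $\textsc{Write}(x,\rho,0)$. We call this a \emph{birth}.
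\end{enumerate}
At the end, the answer $V_x$ is the largest counter among the players that $x$ matches, or $0$ if there is none.

Every call to \textsc{Write} in round $\gamma$ has a \emph{lineage}. This is the sequence of players in rounds $0,\dots,\gamma-1$ that led to it. They all have the same ticket, and the update that last increments one of them is the update that writes the next.

\subsubsection{Space Complexity}

We store the row of a ticket relative to the current row. A player in table $(\beta,\gamma)$ then takes $O(\beta+\gamma+1)$ bits. Since $\sum_{\beta,\gamma}(\beta+\gamma+1)2^{-\delta(\beta+\gamma)}$ converges, the game uses $O(N/t^2+\log^3n)$ bits, including the hash function and the current position. The game ignores all updates after the first $Nu$, so this bound holds even if \eqref{eq:assume} fails.

\subsection{Correctness of the Game}

\subsubsection{Collisions}

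\begin{definition}
An element $x$ is \emph{$(\beta,\gamma)$-confused} if there are a ticket $\rho$ of lane $\beta$ and a $\gamma$-visible position in the $\gamma$-window of $\rho$, holding an element $z\ne x$, such that $(x,\rho)$ and $(z,\rho)$ are both active and have the same cell and signature for round $\gamma$. It is \emph{confused in lane $\beta$} if this holds for some $\gamma$.
\end{definition}

The choices in Table \ref{tab} give
\begin{equation}\label{eq:pi}
\pi_{\beta,\gamma}:=\frac{2^\beta\Lambda_\gamma^2\,16^\gamma\,N/t^2}{c_{\beta,\gamma}\,2^{b_{\beta,\gamma}}}\le A^{-1}2^{-\beta-(r+3)\gamma}.
\end{equation}

\begin{lemma}\label{lem:conf}
\begin{enumerate}
\item[(a)] The probability that $x$ is $(\beta,\gamma)$-confused is at most $\pi_{\beta,\gamma}$. It is at most $2\pi_{\beta,\gamma}$ conditioned on the coins and labels of the occurrences of $x$ and on one given key of $x$ being active.
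\item[(b)] If $x$ is not $(\beta,\gamma)$-confused and matches a player of table $(\beta,\gamma)$, then that player was written and incremented only by occurrences of $x$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) There are $t2^\beta$ tickets, and at most $\Lambda_\gamma R$ positions for each. One such choice has the required properties with probability at most $(4^\gamma/u)\,t^{-2}/(c_{\beta,\gamma}2^{b_{\beta,\gamma}})$. The union bound gives at most $\pi_{\beta,\gamma}$. The conditioning multiplies the contribution of one ticket by $t$, which adds at most $\pi_{\beta,\gamma}$.

(b) A position that writes or increments the player is $\gamma$-visible, lies in the $\gamma$-window of its ticket, and holds an element that matches the player. If that element were not $x$, then $x$ would be confused.
\end{proof}

\subsubsection{The Load on a Cell}

The next lemma bounds the chance that a given update overwrites a player of $x$. It accounts for players that advanced because of collisions. Put
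\[
\phi_\gamma(y)=\min\big\{1,\ (1+f_y/u)^{q-1}2^{-\gamma(q-1)}\big\}.
\]

\begin{lemma}\label{lem:load}
Fix $x$ and a ticket $\rho_0$ of lane $\beta$. Condition on the coins and labels of the occurrences of $x$ and on $(x,\rho_0)$ being active. Let position $j$ hold $y\ne x$. The probability that $x$ is not confused in lane $\beta$ and that update $j$ calls \textsc{Write} on the cell of $(x,\rho_0)$ in table $(\beta,\gamma)$ is at most
\[
\frac{C\,\phi_\gamma(y)}{ut\,c_{\beta,\gamma}}.
\]
\end{lemma}
\begin{proof}
Call a player \emph{pure} if all the updates that wrote or incremented it hold the same element. Consider the lineage of the call, and let $\rho$ be its ticket. Let $s\le\gamma$ be minimal such that its players in rounds $s,\dots,\gamma-1$ are pure. These players were written and incremented only by $y$. So the call in round $s$ was made by an occurrence $j'\le j$ of $y$, and the following event holds:
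\begin{quote}
$G(j',s)$: the ideal counter of $y$, started after $j'$ at value $v_s$, first reaches $v_\gamma$ at position $j$.
\end{quote}
For $s=\gamma$ this just means $j'=j$. The event depends only on the coins of occurrences of $y$ after $j'$. For $s<\gamma$ it says that $T_s+\dots+T_{\gamma-1}$ equals the number of occurrences of $y$ in $(j',j]$. Different $j'$ give different numbers, so Lemma \ref{lem:counter}(b) yields
\begin{equation}\label{eq:reach}
\sum_{j'}P(G(j',s))\le P(T_{\gamma-1}\le f_y)\le4\phi_\gamma(y)\qquad(s<\gamma).
\end{equation}
For $s=\gamma$ the sum is $1$. We now fix $j'$ and $s$ and bound the remaining requirements.

If $s=0$, then $j'$ is $0$-visible, $(y,\rho)$ is active for the ticket $\rho$ drawn at $j'$, and its cell for round $\gamma$ is that of $(x,\rho_0)$. This has probability $1/(ut\,c_{\beta,\gamma})$, independently of $G(j',0)$.

If $s\ge1$, the player in round $s-1$ is not pure, and $j'$ incremented it. So it was also written or incremented by a position $j''$ holding some $z\ne y$. Both $j'$ and $j''$ are $(s-1)$-visible and lie in the $(s-1)$-window of $\rho$. The keys $(y,\rho)$ and $(z,\rho)$ are active and have the same cell and signature for round $s-1$. Moreover $z\neq x$, since otherwise $x$ would be confused.

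Given $j'$, there are at most $2^\beta\Lambda_{s-1}$ choices of $\rho$, and then at most $\Lambda_{s-1}R$ choices of $j''$. The keys $(x,\rho_0)$, $(y,\rho)$ and $(z,\rho)$ are distinct, so their hash values are independent. The coins of $j'$ and $j''$ are independent of each other and of $G(j',s)$. Therefore, given $G(j',s)$, the probability of these requirements and of the equality of cells in round $\gamma$ is at most
\[
2^\beta\Lambda_{s-1}^2R\cdot\frac{16^{s-1}}{u^2}\cdot\frac1{t^2}\cdot\frac1{c_{\beta,s-1}2^{b_{\beta,s-1}}}\cdot\frac1{c_{\beta,\gamma}}=\frac{\pi_{\beta,s-1}}{ut\,c_{\beta,\gamma}}.
\]

It remains to sum over $j'$ and $s$. The case $\gamma=0$ is immediate. For $\gamma\ge1$, use \eqref{eq:reach} and $\sum_s\pi_{\beta,s}\le C$ for the terms with $s<\gamma$. For the term $s=\gamma$, use $\pi_{\beta,\gamma-1}\le8\cdot2^{-3\gamma}\le8\phi_\gamma(y)$.
\end{proof}

\subsubsection{Winning the Game}

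\begin{lemma}\label{lem:win}
If $A$ is a sufficiently large constant, then $P\big(V_x\ge f_x-(A+1)tu\big)\ge1/16$ for every $x$.
\end{lemma}
\begin{proof}
We may assume $f_x\ge tu$. Let $I$ be the set of the first $tu/8$ positions that hold $x$. Suppose that row $a$ contains $n_a\ge1$ positions of $I$. Let $\beta(a)$ be the least $\beta\ge0$ with $2^\beta\ge8n_a/u$; note that $\beta(a)\le\log t$. If $\beta(a)\ge1$, then $n_a>2^{\beta(a)}u/16$. Hence, for every $\beta\ge0$,
\begin{equation}\label{eq:rows}
|\{a:\beta(a)=\beta\}|\le2t\,2^{-\beta}.
\end{equation}

For $i\in I$ in row $a$, let $\rho_i$ be the ticket that $i$ draws in lane $\beta(a)$. Let $B_i$ be the event that $i$ is $0$-visible and $(x,\rho_i)$ is active. Then $P(B_i)=1/(ut)$.

Start the ideal counter of $x$ at value $0$ after $i$. Let $\tau_0=i$, and let $\tau_\gamma$ be the position at which this counter reaches $v_\gamma$, or $\infty$ if it never does. Let $J_\gamma(i)$ be the set of stream positions in $(\tau_\gamma,\tau_{\gamma+1}]$. These sets are independent of $B_i$. We claim that for every position $j$,
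\begin{equation}\label{eq:key}
\sum_{i\in I}P\big(j\in J_\gamma(i)\big)\le2^\gamma u.
\end{equation}
Indeed, for $i<j$ let $h$ be the number of occurrences of $x$ strictly between $i$ and $j$. Then $j\in J_\gamma(i)$ exactly when $T_0+\dots+T_{\gamma-1}\le h<T_0+\dots+T_\gamma$. Different $i$ give different $h$, and the sum of these probabilities over all $h\ge0$ is $E\,T_\gamma$.

We now list six ways in which the player born at $i$ can fail. Here $\beta=\beta(a)$, and all probabilities are conditioned on $B_i$.

\smallskip\noindent
$E_0$: \emph{$B_{i'}$ holds for some other $i'\in I$.} The tickets $\rho_{i'}$ and $\rho_i$ can coincide only when $i'$ is in row $a$, and then they do so with probability $2^{-\beta}$. Hence $P(E_0)\le|I|/(ut)+n_a/(u2^\beta)\le1/4$.

\smallskip\noindent
$E_1$: \emph{$x$ is confused in lane $\beta$.} By Lemma \ref{lem:conf}(a) and \eqref{eq:pi}, $P(E_1)\le C/A$.

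\smallskip\noindent
$E_2$: \emph{the final value of the ideal counter differs by at least $Au$ from the number of its offers.} By Lemma \ref{lem:counter}(a), $P(E_2)\le C/A$. Outside $E_2$ the final value is at least $f_x-(A+1)tu$, and it is below $f_x+Au\le v_{K+1}$.

\smallskip\noindent
$E_3$: \emph{an occurrence of $x$ gives birth in lane $\beta$ with a ticket $\rho\ne\rho_i$, and $(x,\rho)$ has the same cell as $(x,\rho_i)$ in some round.} We have $2^\beta\le t\le N^{1/q}$, $2^K\le2AN^{1/q}$ and $2+2\delta<q$. Therefore
\[
P(E_3)\le\frac{f_x}{ut}\sum_{\gamma\le K}\frac1{c_{\beta,\gamma}}\le\frac{CN^{1/q}\,t\,2^{\delta(\beta+K)}}{A^2N}\le\frac CA\,N^{(2+2\delta)/q-1}\le\frac CA.
\]

\smallskip\noindent
$E_4$: \emph{for some $\gamma\le K$, the set $J_\gamma(i)$ is not contained in the $\gamma$-window of $\rho_i$.} In this case $J_0(i)\cup\dots\cup J_\gamma(i)$ contains the first positions of at least $\Lambda_\gamma$ rows. There are at most $t$ rows. So \eqref{eq:key} and Markov's inequality give
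\[
\sum_{i\in I}P(E_4)\le\sum_\gamma\frac{t\,2^{\gamma+1}u}{A4^\gamma}\le\frac{4tu}{A}.
\]

\smallskip\noindent
$E_5$: \emph{$x$ is not confused in lane $\beta$, and for some $\gamma\le K$ a position $j\in J_\gamma(i)$, in the $\gamma$-window of $\rho_i$ and holding some $y\ne x$, calls \textsc{Write} on the cell of $(x,\rho_i)$ in table $(\beta,\gamma)$.}

Let $y_j$ be the element at position $j$. Let $\Sigma_{\beta,\gamma}$ be the sum of $\phi_\gamma(y_j)$ over all $j$ that lie in the $\gamma$-window of a ticket whose row $a$ has $\beta(a)=\beta$. We bound this sum in two ways. By \eqref{eq:rows},
\[
\Sigma_{\beta,\gamma}\le2t2^{-\beta}\Lambda_\gamma R=2A\,Nu\,2^{2\gamma-\beta}.
\]
By \eqref{eq:assume},
\[
\Sigma_{\beta,\gamma}\le2^{-\gamma(q-1)}\sum_yf_y(1+f_y/u)^{q-1}\le4Nu\,2^{-\gamma(q-1)}.
\]
The set $J_\gamma(i)$ is determined by the coins of $x$, so we may combine Lemma \ref{lem:load} with \eqref{eq:key}. This gives
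\[
\sum_{i\in I}P(E_5)\le\sum_{\beta,\gamma}\frac{C\,2^\gamma u\,\Sigma_{\beta,\gamma}}{ut\,c_{\beta,\gamma}}
\le\frac{Ctu}A\sum_{\beta,\gamma}2^{\delta(\beta+\gamma)}\min\big\{2^{3\gamma-\beta},\,2^{-7\delta\gamma}\big\}.
\]
If $\gamma\le\beta/5$, the summand is at most $2^{-\beta/5}$, because $\delta\le1/7$. If $\gamma>\beta/5$, it is at most $2^{-\delta\gamma}$. So the double series converges, and $\sum_{i}P(E_5)\le Ctu/A$.

\smallskip
Let $W_i$ be the event that $B_i$ holds and none of $E_0,\dots,E_5$ does. The events $W_i$ are disjoint, because of $E_0$. For large $A$ we get
\[
P\Big(\bigcup_{i\in I}W_i\Big)\ge\frac1{ut}\Big(\frac34\cdot\frac{tu}8-\frac{Ctu}A\Big)\ge\frac1{16}.
\]

Suppose that $W_i$ holds. Apply Lemma \ref{lem:conf}(b) along lineages. It shows that every player of lane $\beta$ that $x$ matches descends from a birth at an occurrence $i'$ of $x$, and carries the ideal counter started after $i'$. If its ticket is $\rho_i$, then $i'\ge i$, since otherwise $i'\in I$ and $B_{i'}$ would hold. The time at which an ideal counter leaves a round is a nondecreasing function of the time at which it enters that round. So the counter started after $i'$ enters no round earlier than the one started after $i$.

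It follows by induction on $\gamma$ that, whenever $\tau_\gamma<\infty$, a player with ticket $\rho_i$ and value $v_\gamma$ is placed in table $(\beta,\gamma)$ at time $\tau_\gamma$. This player stays there until it completes the round or the stream ends. Indeed, further calls by $x$ with ticket $\rho_i$ do nothing, and calls by $x$ with other tickets go to other cells ($E_3$). The player does not leave its window ($E_4$). Other elements neither increment it ($E_1$) nor overwrite it ($E_5$). Since $E_2$ fails, we conclude that $V_x\ge f_x-(A+1)tu$.
\end{proof}

\subsubsection{Overestimates Are Rare}

\begin{lemma}\label{lem:over}
For every $x$ and every $\lambda\ge1$ we have $P(V_x>f_x+\lambda u)\le C\lambda^{-r-2}$.
\end{lemma}
\begin{proof}
We may assume $\lambda\ge2$. Choose $s\ge0$ with $2^s\le\lambda/2<2^{s+1}$. By Lemma \ref{lem:conf}(a) and \eqref{eq:pi}, the probability that $x$ is $(\beta,\gamma)$-confused for some $\beta$ and some $\gamma\ge s$ is at most $C\lambda^{-r-3}$.

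Suppose that this does not happen, and that $x$ matches a player whose value exceeds $f_x+\lambda u$. Since $v_s\le\lambda u/2$, this player is in some round $\gamma\ge s$. By Lemma \ref{lem:conf}(b), it and its ancestors in rounds $s,\dots,\gamma-1$ were written and incremented only by $x$. So for some $h\ge1$ the $h$-th occurrence of $x$ is $s$-visible, and the ideal counter started after it at value $v_s$ ends above $f_x+\lambda u$. That counter receives $f_x-h$ offers, so its error exceeds $\lambda u/2+h$. By Lemma \ref{lem:counter}(a), with moment $r+5$, the probability that such an $h$ exists is at most
\[
\sum_{h\ge1}\frac{4^s}u\cdot C\Big(\frac u{\lambda u/2+h}\Big)^{r+5}\le C\,4^s\lambda^{-r-4}\le C\lambda^{-r-2}.\qedhere
\]
\end{proof}

\subsection{Removing the Assumptions}

\begin{proof}[Proof of Theorem \ref{thm:pq}]
Round $N$ up and $t$ down to powers of two. Repeat every update $8N$ times, and divide the answers by $8N$ at the end. The statement is invariant under this scaling, and for a nonempty stream we now have $\bar u\ge8$.

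\emph{Epochs.} Run the algorithm of Fact \ref{fact:track} on all prefixes, and let $\nu_i$ be its estimate after $i$ updates. The \emph{unit} of update $i$ is the least power of two that is at least $8$ and at least $\max_{j\le i}\nu_j/N^{1/q}$. An \emph{epoch} is a maximal interval on which the unit is constant. We cap the unit at a large power of $n$, so there are always $O(\log n)$ epochs.

Condition on the values $\nu_i$, and suppose that they are all correct. Then the epochs are fixed, and the last unit $u^*$ is at most $4\bar u$. The substream of an epoch with unit $u$ has $F_q\le Nu^q$. By H\"older's inequality and $F_0\le N$, it also has $F_1\le Nu$.

\emph{The games.} In each epoch, for each $s\ge0$ with $t_s:=2^st\le N^{1/q}$, play $M(s+1)$ independent games with parameters $N,t_s,u$. Here $M$ is a constant with $(15/16)^M\le2^{-r-1}$. When the epoch ends, freeze its games. When the current unit has grown to $2^au$, discard those with $s<a/2$. The games use
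\[
\sum_{a\ge0}\ \sum_{s\ge a/2}M(s+1)\cdot O\Big(\frac N{4^st^2}\Big)+\log^{O(1)}n=O(N/t^2)+\log^{O(1)}n
\]
bits. The estimate $g'_x$ for an epoch is the maximum of $(V_x-t_su)_+$ over its remaining games, or $0$ if none remains. We let $g_x$ be the sum of these estimates over all epochs, capped at the length of the stream.

\emph{The error.} Consider the epoch with unit $u=2^{-a}u^*$, and let $f'_x$ be the frequency of $x$ in it. For every integer $s\ge a/2$,
\[
P\big(f'_x-g'_x>(A+2)t_su\big)\le2^{-(r+1)s}.
\]
This follows from Lemma \ref{lem:win} if $t_s\le N^{1/q}$, and from $f'_x\le uN^{1/q}$ otherwise. Hence $\nr{(f'_x-g'_x)_+}\le C2^{a/2}tu$. In the other direction, integrating the tail bound of Lemma \ref{lem:over} gives
\[
E\,(g'_x-f'_x)_+^r\le\sum_{s\ge0}M(s+1)\,Cu^rt_s^{-2}\le Cu^r.
\]
Summing over the epochs, we get $\nr{(f_x-g_x)_+}\le Ct u^*$ and $\nr{(g_x-f_x)_+}\le Cu^*$.

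Finally, the error never exceeds the length of the stream, which is $n^{O(1)}$. So the event that some $\nu_i$ is wrong contributes $O(\bar u)$ to both norms, provided that $c'$ is large enough.
\end{proof}

\subsection{Very Small Errors}

When $t\le1$ we can afford a counter for every element.

\begin{lemma}\label{lem:direct}
Fix $r\ge2$ and $c\ge1$, and let $N^{-c}\le t\le1$. For streams over $[N]$ of length at most $N^c$, there is a one-pass algorithm with $O(N\log(2/t))$ bits whose estimates $g_x\ge0$ satisfy $\nr{g_x-f_x}=O(tF_1/N)$.
\end{lemma}
\begin{proof}
Let $\kappa$ be the largest power of two not exceeding $t^2$. At position $i$, let $u$ be the least power of two that is at least $\max\{1,i/N\}$. Keep one counter for each element. When $u$ doubles, round each counter down to an admissible value for the new $u$; this loses at most $\kappa u$. While $u=1$ the counters are exact. By Lemma \ref{lem:counter}(a), each later value of $u$ contributes an error of norm at most $Ctu$. These errors sum to $O(tF_1/N)$.

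A value $V$ has rank at most $2(1+V/u)^3/\kappa$ among the admissible values. So a self-delimiting code stores it in $O(\log(2/t)+V/u)$ bits. The space bound therefore holds while the counters sum to at most $3Nu$. If they ever exceed this, we stop and answer $0$.

Fix a value of $u$. Among the first $Nu$ updates, each increment $Y$ lies in $[0,u]$ and has conditional mean $1$. So the conditional mean of $e^{Y/u}$ is at most $1+(e-1)/u$. Hence these increments sum to more than $3Nu$ with probability at most $e^{(e-1)N-3N}\le e^{-N}$. There are $O(\log N)$ values of $u$, so stopping adds only $O(tF_1/N)$ to the norm of the error.
\end{proof}

\section{Martingale Sketches with Approximate Frequencies}\label{sec:mart}

Fix $k>2$ and put $\sigma=\frac12(\frac12+\frac1k)$, so that $1/k<\sigma<1/2$.

\begin{proposition}\label{prop}
Suppose that $d\le n\le d^3$, $F_0\le d$ and $F_1\le d^{13}$, and that one of the following holds:
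\[
\text{\rm(I)}\quad d^{-1/k}\le\eps\le1,\qquad\qquad\text{\rm(II)}\quad n=d\ \text{ and }\ d^{-\sigma}\le\eps<d^{-1/k}.
\]
Then there is a one-pass algorithm that uses $O\big(d\log(1+\eps^{-2}d^{-2/k})\big)$ bits and outputs $Z$ with $|Z-F_k|=O(\eps F_k)$ with probability at least $0.9$. The constants depend only on $k$.
\end{proposition}

We may assume that $d$ is large, since otherwise we can store all frequencies. We also assume that the stream is nonempty.

\subsection{The Levels}

Choose $q>2$ with $3(1-2/q)<1-2/k$. Then $q<\min\{3,k\}$. Next choose $\alpha>1/k$ and $\eta>0$ such that
\[
q\alpha+\eta<1,\qquad \alpha/(1-\eta)\le\sigma .
\]
This is possible because both inequalities are strict at $\alpha=1/k$, $\eta=0$. Let $r\ge k$ be a large integer constant. Put $t=\eps d^{1/k}$ and $t_+=\max\{t,1\}$. Let $L$ be the least integer with $2^{(1-\eta)L}\ge t_+^2\log d$. For $0\le\ell\le L$ put
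\[
t_\ell=t2^{-\alpha\ell},\qquad N_\ell=\big\lceil c_0d\,2^{-(1-\eta)\ell}\big\rceil,\qquad c_0=200/(1-2^{-\eta}).
\]

Let $h_1,\dots,h_L:[n]\to\{0,1\}$ be chosen independently, each with uniform and pairwise independent values. Put $U_0=[n]$ and $U_{\ell+1}=\{x\in U_\ell:h_{\ell+1}(x)=1\}$. \emph{Level $\ell$} processes the substream of the elements of $U_\ell$, with its own random bits.

Level $L$ stores the exact frequencies of up to $N_L$ elements. Each level $\ell<L$ computes estimates $g_{x,\ell}$, as follows.
\begin{itemize}
\item In case (I) with $t_\ell\ge1$, use Theorem \ref{thm:pq} with parameters $N_\ell$ and $t_\ell$.
\item In case (I) with $t_\ell<1$, use Theorem \ref{thm:pq} with parameters $\lceil N_\ell t_\ell^{-q}\rceil$ and $1$.
\item In case (II), use Lemma \ref{lem:direct} with parameters $N_\ell$ and $t_\ell$. An element is named by its rank in $U_\ell$, which can be computed in $O(\log d)$ bits. The level does nothing if $|U_\ell|>N_\ell$. Here $N_\ell\ge d/\log d$, so the lemma applies.
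\end{itemize}
In parallel, we compute an estimate $\nu$ of $\|f\|_q$ by Fact \ref{fact:track}, with failure probability $0.01$.

\subsubsection*{Space}
Level $L$ uses $O(N_L\log d)=O(d/t_+^2)$ bits. In case (I), the main terms of the other levels sum to
\[
\sum_\ell O\big(N_\ell t^{-2}2^{q\alpha\ell}\big)=O(d/t^2),
\]
because $q\alpha+\eta<1$. In case (II) they sum to $\sum_\ell O\big(N_\ell(\log(2/t)+\ell)\big)=O(d\log(2/t))$. Everything else takes $d^{3(1-2/q)}\log^{O(1)}d=o(d^{1-2/k})$ bits. In both cases the total is $O(d\log(1+t^{-2}))$, as required.

\subsection{The Estimator}

At the end of the stream put
\[
\mu=\nu/d^{1/q},\qquad H_\ell=\mu d^{1/k}2^{-\alpha\ell},\qquad\theta_\ell=\eps^{2/k}H_\ell .
\]
For $\ell<L$, let $\hat g_{x,\ell}=g_{x,\ell}$ if $g_{x,\ell}\ge\theta_\ell$, and let $\hat g_{x,\ell}=0$ otherwise. Let $\hat g_{x,L}=f_x$. Starting from $W_0=[n]$, define
\[
R_\ell=\{x\in W_\ell:g_{x,\ell}\ge H_\ell\},\qquad W_{\ell+1}=\{x\in W_\ell\setminus R_\ell:h_{\ell+1}(x)=1\}.
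\]
Note that $W_\ell\subseteq U_\ell$. We say that the elements of $R_\ell$ \emph{retire} at level $\ell$. The output is
\[
Z=\sum_{\ell=0}^L2^\ell\sum_{x\in W_\ell}\hat g_{x,\ell}^{\,k}\ -\ \sum_{\ell=0}^{L-1}2^{\ell+1}\sum_{x\in W_{\ell+1}}\hat g_{x,\ell}^{\,k}.
\]
It can be evaluated to any inverse polynomial precision by scanning $x=1,\dots,n$, with polylogarithmic extra space.

If every $\hat g_{x,\ell}$ were replaced by $f_x$, this sum would telescope to $F_k$. So, with $e_{x,\ell}=\hat g_{x,\ell}^{\,k}-f_x^k$,
\begin{equation}\label{eq:tele}
Z-F_k=\sum_{\ell<L}2^\ell\sum_{x\in R_\ell}e_{x,\ell}\ +\ \sum_{\ell<L}2^\ell\sum_{x\in W_\ell\setminus R_\ell}\big(1-2h_{\ell+1}(x)\big)e_{x,\ell}.
\end{equation}

\subsection{Proving Proposition \ref{prop}}

Condition on a correct value of $\nu$. By H\"older's inequality,
\begin{equation}\label{eq:mu}
\|f\|_q/d^{1/q}\le\mu,\qquad H_\ell\le2\|f\|_k2^{-\alpha\ell}.
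\end{equation}

\subsubsection*{Good levels}
Fix a set $X\subseteq[n]$ of size $d$ that contains all elements of the stream. Call level $\ell$ \emph{good} if
\[
|U_\ell\cap X|\le N_\ell\qquad\text{and}\qquad\sum_{x\in U_\ell}f_x^q\le N_\ell F_q/d.
\]
By Markov's inequality, each condition fails with probability at most $2^{-\eta\ell}/c_0$. So all levels are good with probability at least $0.99$.

Put $\Delta_{x,\ell}=g_{x,\ell}-f_x$. On a good level, the $\ell_q$-norm of the substream divided by $N_\ell^{1/q}$ is at most $\mu$. In case (II) this quantity also bounds the length of the substream divided by $N_\ell$. Thus, conditioned on any good $U_\ell$ that contains $x$, Theorem \ref{thm:pq} and Lemma \ref{lem:direct} give
\begin{equation}\label{eq:delta}
\nr{\Delta_{x,\ell}}\le Ct_\ell\mu=C\eps H_\ell,\qquad\nr{(\Delta_{x,\ell})_+}\le C\mu .
\end{equation}

\subsubsection*{No large overestimates}
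For $\ell<L$ we have $2^{\alpha\ell}\le t_+^{2\sigma}\log d$. It follows that
\[
\theta_\ell/\mu\ge\frac{\eps^{2/k}d^{1/k}}{t_+^{2\sigma}\log d}\ge\frac{d^{(1-2\sigma)/k}}{\log d}.
\]
In case (II) the last step uses $\eps\ge d^{-\sigma}$. In case (I) the middle expression equals $\eps^{2/k-2\sigma}d^{(1-2\sigma)/k}/\log d$, and $\eps\le1$.

Take $r$ large, and apply the second bound of \eqref{eq:delta} with a union bound over the at most $d^3L$ pairs $(x,\ell)$. With probability at least $0.99$, we have $\Delta_{x,\ell}\le\theta_\ell/2$ for all good levels $\ell<L$ and all $x\in U_\ell$. This inequality implies $\hat g_{x,\ell}\le2f_x$.

Define $e^*_{x,\ell}=e_{x,\ell}$ if level $\ell$ is good and $\hat g_{x,\ell}\le2f_x$, and $e^*_{x,\ell}=0$ otherwise. With probability at least $0.98$, replacing $e$ by $e^*$ does not change \eqref{eq:tele}. We bound the two resulting sums in expectation, using
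\begin{equation}\label{eq:lip}
|e^*_{x,\ell}|\le k(2f_x)^{k-1}\,|\hat g_{x,\ell}-f_x| .
\end{equation}

\subsubsection*{Elements that retire}
If $x\in R_\ell$ and $e^*_{x,\ell}\ne0$, then $\hat g_{x,\ell}=g_{x,\ell}$ and $H_\ell\le2f_x$. Also $P(x\in U_\ell)=2^{-\ell}$. By \eqref{eq:delta} and \eqref{eq:lip},
\[
E\sum_{\ell<L}2^\ell\sum_{x\in R_\ell}|e^*_{x,\ell}|\le C\sum_xf_x^{k-1}\sum_{\ell:\,H_\ell\le2f_x}\eps H_\ell\le C\eps F_k ,
\]
because the $H_\ell$ decrease geometrically.

\subsubsection*{Elements that do not retire}
Let $x\in W_\ell\setminus R_\ell$, and write $\Delta=\Delta_{x,\ell}$. If $g_{x,\ell}\ge\theta_\ell$, we use \eqref{eq:lip} and $f_x\le H_\ell+|\Delta|$. If $g_{x,\ell}<\theta_\ell$, we use $|e^*_{x,\ell}|\le f_x^k$ and $f_x\le\theta_\ell+|\Delta|$. In either case,
\[
(e^*_{x,\ell})^2\le Cf_x^k\Big((H_\ell+|\Delta|)^{k-2}\Delta^2+(\theta_\ell+|\Delta|)^k\Big).
\]
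Condition on a good $U_\ell$ that contains $x$. By \eqref{eq:delta} and $\theta_\ell^k=\eps^2H_\ell^k$, the right side has mean at most $C\eps^2H_\ell^kf_x^k$.

The sets $W_\ell,R_\ell$ and the numbers $e^*_{x,\ell}$ are independent of $h_{\ell+1}$. So, by pairwise independence and \eqref{eq:mu}, the $\ell$-th term of the second sum in \eqref{eq:tele} has second moment
\[
4^\ell\,E\sum_{x\in W_\ell\setminus R_\ell}(e^*_{x,\ell})^2\le C\,2^\ell\eps^2H_\ell^kF_k\le C\eps^2F_k^2\,2^{-(\alpha k-1)\ell}.
\]
Since $\alpha k>1$, the square roots of these bounds sum to at most $C\eps F_k$.

Thus \eqref{eq:tele}, with $e^*$ in place of $e$, has expected absolute value $O(\eps F_k)$. By Markov's inequality it is $O(\eps F_k)$ with probability at least $0.99$. All the failure probabilities together are below $0.1$. \qed

\section{Proving Theorem \ref{thm:sparse}}\label{sec:sparse}

We first remove the bound on the length of the stream, by sampling at a rate that is set by a Morris-type counter.

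\begin{lemma}\label{lem:long}
Let $F_0\le d$, and let $Q=\Theta(d/\eps)$ be a sufficiently large power of two. With $O(\log Q+\log\log m)$ bits, one can generate subsampled streams, of which at most three are in use at any time and each has length at most $Q^6$. At the end one of them is selected. With probability at least $0.95$, its frequency vector $f'$ and its known sampling rate $p$ satisfy $\|f'/p-f\|_k\le\eps\|f\|_k$.
\end{lemma}
\begin{proof}
Divide the stream into phases $0,1,\dots$, where each update ends phase $j$ with probability $Q^{-j-1}$. Substream $j$ is in use during phases $j$, $j+1$ and $j+2$. It receives each update of these phases with probability $p_j=\min\{1,Q^{1-j}\}$, and it is cut off after $Q^6$ updates. If the last update is in phase $J$, select $j=\max\{0,J-2\}$. We cap the phase number at $\log m+2$. Storing it and simulating the coins then takes the stated space.

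Let $Q^b\le F_1<Q^{b+1}$, with $b$ an integer. With probability at least $0.98$, phases $0,\dots,b-2$ have total length at most $200Q^{b-1}$, and phase $b+1$ would last at least $Q^{b+1}$ updates. Condition on phase lengths with these properties. Then $b-1\le J\le b+1$, so $b-3\le j\le\max\{0,b-1\}$.

The selected substream therefore misses a prefix of at most $200F_1/Q$ updates. Its expected length is at most $F_1Q^{1-j}\le Q^5$. Either $p_j=1$, or $p_j\ge Q^2/F_1$, so the sampling error has expected squared $\ell_2$-norm at most $F_1^2/Q^2$. By Markov's inequality, with probability at least $0.98$ the substream is not cut off and
\[
\|f'/p_j-f\|_k\le\|f'/p_j-f\|_2\le210F_1/Q\le210\,d\,\|f\|_k/Q .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sparse}]
Let $C$ be a large constant. Replace $\eps$ by $\eps/C$ and $d$ by $\lceil C^kd\rceil$, so that $\eps\ge d^{-1/k}$ still holds.

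Reduce each element modulo a random prime among the first $\lceil100d^2\log n\rceil$ primes, and then apply a pairwise independent hash function into $[d^3]$. This takes $O(\log d+\log\log n)$ bits. With probability at least $0.98$, no two elements of the stream collide.

Run case (I) of Proposition \ref{prop} on each substream of Lemma \ref{lem:long}; note that $Q^6\le d^{13}$ for large $d$. Output the selected answer multiplied by $p^{-k}$. With probability at least $2/3$ its relative error is $O(\eps)$, which is within the original accuracy if $C$ is large.
\end{proof}

\section{Proving Theorem \ref{thm:main}}\label{sec:main}

Put $t=\eps n^{1/k}$ and $\Phi=n\log(1+\min\{t^{-2},m/n\})$.

\subsection{The Upper Bound}

Storing all frequencies in self-delimiting codes takes $O(n\log(1+m/n))$ bits, by concavity and $m\ge n$. So it suffices to achieve $O(n\log(1+t^{-2})+\log\log m)$ bits. This expression changes by only a constant factor when $\eps$ is divided by a constant. Hence it suffices to obtain relative error $O(\eps)$.

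Apply Lemma \ref{lem:long} with $d=n$. If $\eps\ge n^{-\sigma}$, run Proposition \ref{prop} on each substream, with $d=n$. If $\eps<n^{-\sigma}$, store the frequencies of each substream exactly. This takes $O(n\log(n/\eps))=O(n\log(1/\eps))$ bits. Since $\sigma>1/k$, that is $O(n\log(1+t^{-2}))$.

\subsection{The Lower Bound}

By taking a median, we may assume success probability $0.9$. We use the following result; for constant $\eps$ see also \cite{cks}.

\begin{fact}[{\cite[Theorem 1.3]{wz}}]\label{fact:wz}
Fix $k>2$ and let $\eps=\Omega(n^{-1/k})$. Every one-pass algorithm that approximates $F_k$ within a factor $1+\eps$ with probability $0.9$, on insertion-only streams over $[n]$, uses $\Omega(\eps^{-2}n^{1-2/k})$ bits. The streams in the proof have length $O(n)$.
\end{fact}

Apply this to a small constant fraction of the universe, so that the streams have length at most $n\le m$. We obtain the bound $\Omega(\Phi)$ when $t$ exceeds a suitable constant $t_0$. A smaller $\eps$ only makes the problem harder, so we also obtain $\Omega(n)$ when $t\le t_0$.

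Now let $t\le t_0$, and put $M=\lfloor\min\{c/t,\,m/(3n)\}\rfloor$ for a small constant $c=c(k)>0$. If $M<16$, then $\Phi=O(n)$ and we are done. Otherwise $\Phi=O(n\log M)$, and we use the device of appending one very frequent element, as in \cite{gan12,lw,wz}.

Feed the algorithm a uniformly random frequency vector $a\in\{0,\dots,M\}^n$, and let $\Pi$ be its state. To recover $a_x$ from $\Pi$, ask for the answer twice: once immediately, and once after appending $S=\lceil Mn^{1/k}\rceil$ copies of $x$. The stream has length at most $3Mn\le m$. The two moments differ by $\psi(a_x)$, where $\psi(y)=(S+y)^k-y^k$. For $y\ge0$ we have $\psi'(y)\ge kS^{k-1}$.

Both moments are at most $(2^k+1)S^k$, and $\eps S\le2c$. So for small $c$, with probability at least $0.8$, the difference of the two answers is within $S^{k-1}$ of $\psi(a_x)$. This determines $a_x$. The coordinates of $a$ are independent, so Fano's inequality gives
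\[
I(a;\Pi)\ge\sum_xI(a_x;\Pi)\ge n\big(0.8\log(M+1)-1\big)=\Omega(\Phi).
\]

Finally, consider the streams that repeat one element $4^j$ times, for $0\le j\le\log_4m$. Their sets of acceptable answers are disjoint. So the sum of the success probabilities over these streams is at most the number of memory states. Hence there are $\Omega(\log m)$ states, and $\Omega(\log\log m)$ bits are needed. This completes the proof of Theorem \ref{thm:main}. \qed

\end{document}
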